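\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\row}{\mathbf{e}}
\newcommand{\col}{\mathbf{e}^*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
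\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Subconvexity for Rankin--Selberg $L$-functions of all ranks]{Subconvexity for Rankin--Selberg $L$-functions of all ranks with some wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a fixed cuspidal automorphic representation of $\GL_m$ over $\Q$, and let $\pi$ vary over cuspidal representations of $\GL_n$ of bounded weight and of level prime to that of $\sigma$. For all $m$ and $n$ we prove a subconvex bound for $L(\frac12,\pi\times\sigma)$ in the full analytic conductor, provided that an arbitrarily small power of that conductor comes from primes at which all parameters of $\pi$ are sufficiently ramified. At the remaining places the conductor may drop.
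\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $\GL_n$ and $\GL_m$ over $\Q$, with $\sigma$ fixed. Write $C(\pi)=C(\pi_\infty)C(\pi_\fin)$ for the analytic conductor. The convexity bound is
\[
L(\tfrac12,\pi\times\sigma)\ll C(\pi)^{m/4+\eps},
\]
and the subconvexity problem asks for a smaller exponent. Michel and Venkatesh \cite{MV} solved it for $m,n\le2$.

In general rank, Nelson \cite{N2} treated $m=1$ in the spectral aspect, assuming that all archimedean parameters have comparable size. Hu and Nelson \cite{HN2} extended this to a varying set $S$ of places. If $\pi$ satisfies their uniformity condition at each place of $S$, with total size $T$, then
\begin{equation}\label{eq:HN}
L(\tfrac12,\pi)\ll (T^n)^{1/4-\delta}\,C(\pi^S)^{1/2}.
\end{equation}
Yang \cite{Y} treated $\GL_{n+1}\times\GL_n$ under uniform growth at infinity, and deduced $t$-aspect bounds for $\GL_n\times\GL_m$ when $m\mid n+1$. Analogues for $\mathrm U_{n+1}\times\mathrm U_n$ are in \cite{N1,Mar,HN1}.

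These results share two restrictions. The first concerns the ranks, which must fit into a period for groups of adjacent size. The second is that nearly all of the conductor must satisfy the uniformity condition. In \eqref{eq:HN}, for instance, the rest of the conductor carries twice the convexity exponent. Conductor dropping is singled out in \cite[\S1.4]{HN1} as the most serious limitation of the method.

This paper gives a different method. It applies to all ranks, and it needs a non-degeneracy condition only on a small part of the conductor.

\subsection{Wild ramification at finite places}
The local Langlands correspondence attaches to $\pi_p$ a semisimple representation of the Weil group (we forget the monodromy operator). We call its irreducible summands the \emph{constituents} of $\pi_p$, and write $a(V)$ for the conductor exponent of a constituent $V$.

\begin{definition}
Let $Q$ be a positive integer. We say that $\pi$ is \emph{$Q$-wild} if, whenever $p^b\,\|\,Q$ with $b\ge1$, every constituent $V$ of $\pi_p$ satisfies
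\[
a(V)\ge 2b\quad\text{if }\dim V=1,\qquad a(V)\ge 4b\dim V\quad\text{if }\dim V\ge2 .
\]
\end{definition}

These are only lower bounds, so the constituents may have very different conductors, of either parity. The condition at $p^b$ holds in the following cases.
\begin{itemize}
\item $\pi_p$ is induced from characters whose conductors are divisible by $p^{2b}$. This includes the twist of an unramified representation by such a character.
\item $\pi_p$ is supercuspidal, with conductor exponent at least $4bn$.
\item $\pi_p$ is a subquotient of a representation induced from ones that satisfy the condition.
\end{itemize}

The component $\pi_\infty$ is a subquotient of a representation induced from characters $\sgn^{\epsilon_i}|\cdot|^{s_i}$. We say that $\pi$ has \emph{weight at most $A$} if $|\Re s_i|\le A$ for all $i$. The imaginary parts of the $s_i$ are not restricted.

\subsection{Main results}

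\begin{theorem}\label{thm:main}
Let $m,n\ge1$ and $\eta>0$. There exists $\delta=\delta(m,n,\eta)>0$ with the following property. Let $\sigma$ and $\pi$ be unitary cuspidal automorphic representations of $\GL_m$ and $\GL_n$ over $\Q$, of coprime levels, with $\pi$ of weight at most $A$. Suppose that $\pi$ is $Q$-wild for some integer $Q$ with
\begin{equation}\label{eq:range}
C(\pi)^{\eta}\le Q\le C(\pi)^{1/(5n)} .
\end{equation}
Then
\begin{equation}\label{eq:main}
L(\tfrac12,\pi\times\sigma)\ll_{n,\sigma,\eta,A} C(\pi)^{m/4-\delta}.
\end{equation}
\end{theorem}

We record two special cases. In the first, take $b=\lfloor a_p/5n\rfloor\ge a_p/10n$ in the theorem.

\begin{corollary}[Level aspect]
Let $\pi$ have weight at most $A$ and level prime to that of $\sigma$. Suppose that $\pi_p$ is supercuspidal with conductor exponent $a_p\ge5n$ for all $p$ in some set of primes with $\prod_p p^{a_p}\ge C(\pi)^\eta$. Then \eqref{eq:main} holds for some $\delta=\delta(m,n,\eta)>0$.
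\end{corollary}

\begin{corollary}[Twists]
Let $\pi$ have weight at most $A$, let $t\in\R$, and let $\chi$ be a primitive Dirichlet character of conductor $q$. Assume that $q$ and the levels of $\pi$ and $\sigma$ are pairwise coprime, and put $C=C(\pi\otimes\chi|\cdot|^{it})$. Suppose that there is an integer $Q\ge C^\eta$ such that
\[
Q^5\mid q,\qquad\text{or}\qquad Q^2\mid q\ \text{ and }\ Q^{5n}\le C .
\]
Then, for some $\delta=\delta(m,n,\eta)>0$,
\[
L(\tfrac12+it,(\pi\otimes\chi)\times\sigma)\ll_{n,\sigma,\eta,A}C^{m/4-\delta}.
\]
\end{corollary}

This follows by applying the theorem to $\pi\otimes\chi|\cdot|^{it}$, since $C\ge q^n$. For fixed $\pi$ and $\sigma$ of any ranks it gives the bound $q^{mn/4-\delta}$ at the central point whenever each prime factor of $q$ occurs at least five times. It also applies when $\pi$ has a large prime level $p_0$ and $\chi$ has conductor $p^2$, with $p$ a small power of $p_0$. In that example almost all of the conductor comes from a place where $n-1$ of the $n$ parameters are unramified.

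\begin{remark}
Theorem \ref{thm:main} does not settle the subconvexity problem in general. It says nothing about twists of squarefree conductor or about the pure $t$-aspect. Because of the upper bound in \eqref{eq:range}, it does not contain \eqref{eq:HN}: it omits twists of a fixed $\pi$ by characters of conductor $p^2$. Our $\delta$ is explicit but very small.
\end{remark}

\subsection{Sketch of proof}
We work on an auxiliary group $\GL_r$, where $r=mk$ is chosen so that $Q^{2r}$ is close to a power $C(\pi)^j$. The product
\[
\prod_{i=1}^k L(\tfrac12+\nu_i,\pi\times\sigma)^j
\]
is the integral of an Eisenstein series, induced from $k$ copies of $\sigma$, against a Poincar\'e series $\Psi$ built from the Euler factors of $\pi$. No vector in $\pi$ is ever chosen, so the places of bad ramification cost nothing. The Cauchy--Schwarz inequality on the mirabolic quotient recovers exactly the convexity bound.

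The saving comes from a support property, and no amplifier is used. By construction, $\Psi$ lives on lattices that have a short vector in a given class modulo $Q$. The functional equations of $L(s,\pi\times\tau)$, for all $\tau$ in the spectrum of $\GL_r$, give a second expansion of $\Psi$. It shows that the \emph{dual} lattice must also have a short vector in a given class. Wildness is used here, to exclude poles and to control the local $\gamma$-factors at the primes dividing $Q$.

The Eisenstein series is invariant under the unit group of $(\Z/Q)[\theta]$, where $\theta$ is a regular nilpotent matrix. A unit $z$ multiplies one of the two classes by $z$ and the other by $z^{-1}$. A Kloosterman sum bound then shows that the two conditions are rarely satisfied together.

Several ingredients come from earlier work. The use of Eisenstein wave packets to produce a power of an $L$-function, and the control of their growth by Rankin--Selberg unfolding, are due to Nelson \cite{N2}. The vectors at the primes dividing $Q$ are those of \cite{HN1,HN2}. The use of their invariance under a centralizer goes back to \cite{NV,N1}. Our summation formula is in the spirit of Braverman--Kazhdan \cite{BK}, and an auxiliary spectral family also underlies Munshi's $\GL_2$ delta method \cite{Mu}.

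\subsection{Organization of the paper}
In \S\ref{sec:notation} we fix notation and parameters. In \S\ref{sec:local} we study the local vectors, and in \S\ref{sec:sum} we prove the summation formula. The wave packets are constructed and estimated in \S\ref{sec:eis}. The lattice point count is in \S\ref{sec:count}. We prove Theorem \ref{thm:main} in \S\ref{sec:proof}.

\section{Basic notation}\label{sec:notation}

\subsection{Groups}
Let $G=\GL_r$ and $[G]=G(\Q)\backslash G(\A)$. Let $B$ be the upper triangular Borel subgroup, $N$ its unipotent radical and $\delta_B$ its modular character. Let $w_0$ be the long Weyl element, $K=\prod_vK_v$ the standard maximal compact subgroup, and $K(p^b)\le K_p$ the principal congruence subgroup. Smaller general linear groups are embedded in the upper left corner, and a subscript gives the rank when needed.

Put $\row=(0,\dots,0,1)$ and $\col={}^t(1,0,\dots,0)$. The row $\row g$ and the column $g^{-1}\col$ depend only on $Ng$. The mirabolic subgroup $P$ is the stabilizer of $\row$.

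Let $\psi$ be the standard character of $\A/\Q$, and put $\psi(u)=\psi(\sum_i u_{i,i+1})$ for $u\in N$. Haar measures give volume one to $K_p$, to $N(\Z_p)$ and to adelic quotients of unipotent groups. We identify functions on $G$ with measures. For a function $F$ and a measure $\mu$, put
\[
(F*\mu)(g)=\int F(gx^{-1})\,d\mu(x).
\]
Then $\int (F*\mu)\,\varphi=\int F\cdot R(\mu)\varphi$, where $R$ is right translation. For a representation $\tau$ we write $\tau_s=\tau\otimes|\det|^s$.

\subsection{$L$-functions}
We write $L(s,\cdot)$ for the finite part of an $L$-function, and $L^S(s,\cdot)$ for the part away from $S$. We use the analytic continuation, functional equation and polynomial growth of Rankin--Selberg $L$-functions \cite{JPSS,MW1}. Local $\gamma$-factors are multiplicative and agree with those of the Langlands parameters.

The inverse roots of $L(s,\pi_p)$ have absolute value at most $p^{1/2-1/(n^2+1)}$ for every $p$ \cite{MS}. By Li's theorem \cite{Li},
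\begin{equation}\label{eq:Li}
L(1+\eps,\pi\times\tilde\pi)\ll C(\pi)^\eps .
\end{equation}
The resulting convexity bound, for entire $L(s,\pi\times\sigma)$, is
\begin{equation}\label{eq:convex}
L(\tfrac12+z,\pi\times\sigma)\ll C(\pi)^{m(1/4-\Re z/2)+\eps}(1+|z|)^{O(1)}\qquad(|\Re z|\le\tfrac12).
\end{equation}

\subsection{Parameters}
From now on $\pi,\sigma,Q$ are as in Theorem \ref{thm:main}. We put $C=C(\pi)$, and we may assume that $C$ is large. Implied constants may depend on $n,\sigma,\eta,A$ and on $\eps$, which denotes an arbitrarily small positive number.

Let $\beta=\log C/(2\log Q)$, so that $5n/2\le\beta\le1/(2\eta)$. By Dirichlet's approximation theorem applied to $\beta/10m$, there are integers $1\le j\le1000m$ and $k\in10\Z$ such that
\begin{equation}\label{eq:r}
|j\beta-r|\le\tfrac1{100},\qquad r:=mk .
\end{equation}
Then $r$ is even and $10\le r\ll_{m,\eta}1$. As there are finitely many possible pairs $(j,k)$, we regard them as fixed. Put $d=nj$. Since $d\le\frac25(r+\frac1{100})$, we have
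\begin{equation}\label{eq:d}
2d\le\tfrac9{10}(r-1).
\end{equation}

Let $S_0$ consist of $\infty$ and the primes at which $\sigma$ ramifies. Let $\ell$ be the least prime at which $\pi$ and $\sigma$ are both unramified, so that $\ell\ll\log C$. Let $Q'$ be the least power of $\ell$ with $(Q')^{r-1}\ge Q^{1/4}$. Put
\begin{equation}\label{eq:M}
M=QQ',\qquad S=S_0\cup\{p:p\mid M\}.
\end{equation}
Thus $(Q')^{r-1}=Q^{1/4+o(1)}$. The factor $Q'$ serves only to bring two lengths into the range required in \S\ref{sec:count}.

Finally, let $\theta\in\Mat_r(\Z)$ have ones just below the diagonal and zeros elsewhere.

\section{Localized vectors}\label{sec:local}

In this section $p^b\,\|\,M$ with $b\ge1$, groups are taken over $\Q_p$, and the rank $r$ is arbitrary. Implied constants depend only on $r$. The support and uniqueness statements below are special cases of results in \cite[\S3--4]{HN2}; we include short proofs.

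\subsection{Whittaker functions}
Define a character of $K(p^b)$ and the corresponding idempotent by
\[
\chi_\theta(1+x)=\psi(M^{-2}\tr x\theta),\qquad e_\theta=\vol(K(p^b))^{-1}\chi_\theta^{-1}1_{K(p^b)} .
\]
Note that $\tr x\theta=\sum_i x_{i,i+1}$. Put
\[
a=\diag(M^{1-r},M^{3-r},\dots,M^{r-1}),\qquad c=\delta_B(a)^{1/2}p^{-br(r-1)/4}.
\]
On any smooth representation $\tau$, define the operator
\[
\cE_p=c\,\tau(e_\theta)\tau(a^{-1}).
\]
For $u\in N\cap K(p^b)$ we have $\psi(aua^{-1})=\chi_\theta(u)$. We may therefore define a function $f_p$, supported on $NaK(p^b)$, by
\begin{equation}\label{eq:fp}
f_p(ua\kappa)=\mathsf v^{-1/2}\psi(u)^{-1}\chi_\theta(\kappa)^{-1},
\end{equation}
where $\mathsf v=\vol(N\backslash NaK(p^b))\asymp\delta_B(a)^{-1}p^{-br(r+1)/2}$. It has norm one in $L^2(N\backslash G)$.

\begin{lemma}\label{lem:W}
Let $W$ be a right $K_p$-invariant $\psi$-Whittaker function with a central character.
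\begin{enumerate}[(i)]
\item $(\cE_pW)(a)=cW(1)$. Consequently $\int_{N\backslash G}f_p\cdot\cE_pW=c_pW(1)$, where $c_p=c\,\mathsf v^{1/2}\asymp p^{-br^2/2}$.
\item If the central character is unitary, then $\int_{N_{r-1}\backslash\GL_{r-1}}|\cE_pW|^2\asymp|W(1)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\kappa\in K(p^b)$ as $u\kappa_-$, with $u\in N\cap K(p^b)$ and $\kappa_-$ lower triangular. Then $a\kappa_-a^{-1}\in K_p$, so $W(a\kappa a^{-1})=\chi_\theta(\kappa)W(1)$. This gives (i).

For (ii), let $a'=M^{1-r}a\in\GL_{r-1}$ and $W_1(g)=(\cE_pW)(a'g)$. Then $W_1$ transforms on the left under $N$ by $\psi(M^{-2}\sum u_{i,i+1})$, and on the right under $K(p^b)$ by $\chi_\theta$. Suppose that $W_1(h)\ne0$, with $h\in\GL_i$ and $i<r$. For $x\in p^b\Z_p^i$, let $u(x)\in N$ have $x$ in column $i+1$. The identity $hu(x)=u(hx)h$ gives $\psi(M^{-2}(hx)_i)=\psi(M^{-2}x_i)$. So the last row of $h$ is congruent to $(0,\dots,0,1)$ modulo $p^b$, and $h\in N_i\GL_{i-1}K_i(p^b)$.

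By descending induction on $i$, the restriction of $\cE_pW$ to $\GL_{r-1}$ is supported on $N_{r-1}a'K_{r-1}(p^b)$. There it has absolute value $c|W(1)|$. Modulo $N_{r-1}$, this set has volume
\[
\asymp\delta_B(a)^{-1}|\det a'|\,p^{-br(r-1)/2}=c^{-2}.\qedhere
\]
\end{proof}

\subsection{The induced model}
For $t\in\C^r$, let $I(t)$ be the representation induced from the character $\prod|b_{ii}|^{t_i}$ of $B$, and let $v_t$ be its normalized spherical vector. Let $f_t\in I(t)$ be supported on $Bw_0K(p^b)$, with $f_t(w_0\kappa)=p^{br(r-1)/4}\chi_\theta(\kappa)$.

\begin{lemma}\label{lem:ind}
We have
\[
\cE_pv_t=f_t\prod_{i<i'}p^{b(t_i-t_{i'})}\bigl(1-p^{-1-t_i+t_{i'}}\bigr).
\]
This vector is fixed by $\Z_p[\theta]^\times$.
\end{lemma}

\begin{proof}
Suppose that $f\in I(t)$ transforms by $\chi_\theta$ and that $f(\kappa)\ne0$ for some $\kappa\in K_p$. Then $\chi_\theta$ is trivial on $\kappa^{-1}B\kappa\cap K(p^b)$, so $\kappa\theta\kappa^{-1}$ is strictly upper triangular modulo $p^b$. The images of its powers modulo $p^b$ therefore form the standard flag, and $\kappa\in Bw_0K(p^b)$. Hence the $\chi_\theta$-eigenspace is spanned by $f_t$.

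An element $y\in\Z_p[\theta]^\times$ normalizes $\chi_\theta$, so it preserves this line. It acts trivially because $w_0yw_0^{-1}\in B(\Z_p)$.

To find the scalar, we compare Jacquet integrals at $a$. For $u\in N$ we have $w_0u\in Bw_0K(p^b)$ only if $u\in K(p^b)$. Substituting $u\mapsto aua^{-1}$ gives
\[
\int_Nf_t(w_0ua)\psi(u)^{-1}\,du=c\prod_{i<i'}p^{-b(t_i-t_{i'})}.
\]
By Lemma \ref{lem:W}(i) and the Casselman--Shalika formula \cite{CS}, the corresponding value for $\cE_pv_t$ is $c\prod_{i<i'}(1-p^{-1-t_i+t_{i'}})$.
\end{proof}

\subsection{A local estimate}
Write $r=r'+r''$ with $r'\ge0$ and $r''\ge1$, and $t=(t',t'')$. Primes will refer to $G'=\GL_{r'}$ and $G''=\GL_{r''}$. Let $1<s\le2$, and assume that $I(t'+s/2)$ and $I(t'')$ are irreducible and unitary.

By induction in stages, a vector $\xi\in I(t)$ is a function on $G$ with values in $I(t')\otimes I(t'')$. We give the first factor the unitary norm of $I(t'+s/2)$, with $\|v_{t'}\|=1$. We map the second factor to its Whittaker model, so that $v_{t''}$ takes the value one at the identity. This turns $\xi(\kappa)$ into an $I(t')$-valued function $W''_{\xi(\kappa)}$ on $G''$. With $\Phi_p$ the characteristic function of $\Z_p^{r''}$, put
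\begin{equation}\label{eq:N}
\cN_p(\xi)=\int_{K_p}\int_{N''\backslash G''}\|W''_{\xi(\kappa)}(g)\|^2\,\Phi_p(\row g)\,|\det g|^s\,dg\,d\kappa .
\end{equation}

\begin{lemma}\label{lem:N}
We have $\cN_p(\cE_pv_t)\ll p^{br^2(s-1)}$.
\end{lemma}

\begin{proof}
Write $w_0=\diag(w_0',w_0'')w$. Then $f_t(w)=p^{br'r''/2}f_{t'}\otimes f_{t''}$. By Lemma \ref{lem:ind},
\[
(\cE_pv_t)(w)=p^{br'r''/2}\,\gamma\;\cE'_pv_{t'}\otimes\cE''_pv_{t''},\qquad
\gamma=\prod_{i\le r'<i'}p^{b(t_i-t_{i'})}\bigl(1-p^{-1-t_i+t_{i'}}\bigr).
\]
The real parts of the entries of $t'+s/2$, and of $t''$, lie in $(-\frac12,\frac12)$ and sum to zero. Hence
\[
|\gamma|\le p^{-bsr'r''/2}(2p^{s/2})^{r'r''}\ll1 .
\]
The $\kappa$-integrand in \eqref{eq:N} is supported on a single double coset under $K(p^b)$ and the integral points of the parabolic subgroup of type $(r',r'')$. It is constant there, and the coset has volume at most $p^{-br'r''}$.

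By Bernstein's theorem \cite{Be}, the unitary norm of a generic representation is proportional to the $L^2$-norm in its Kirillov model. For a spherical vector $W$, the latter is at least $|W(1)|$. So Lemma \ref{lem:W}(ii) gives $\|\cE_p'v_{t'}\|\ll1$.

It remains to treat the Whittaker function $W$ of $\cE_p''v_{t''}$. By the Iwasawa decomposition,
\begin{equation}\label{eq:iw}
\int_{N''\backslash G''}|W|^2\Phi_p(\row g)|\det g|^s\,dg\ll\int_{K_p''}\int_{N_{r''-1}\backslash\GL_{r''-1}}|W(h\kappa)|^2|\det h|^{s-1}\,dh\,d\kappa .
\end{equation}
As $W$ is $K''(p^{2b})$-invariant, we have $|\det h|\le p^{br^2}$ on the support. The Kirillov norm is $K_p''$-invariant, and it is $O(1)$ by Lemma \ref{lem:W}(ii).
\end{proof}

\section{A summation formula}\label{sec:sum}

We now encode the functional equations of $L(s,\pi\times\tau)^j$ as an equality of two convolution operators on $[G]$. At each place we define measures $\mu_v$ and $\mu_v^*$ on $G(\Q_v)$. Let $a_p$ be the conductor exponent of $\pi_p$.

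\subsection{Local transforms}
Let $h\in C_c^\infty(G(\Q_v))$, and let $\chi$ be a character of $\Q_v^\times$. Put $\Phi=h\cdot\chi^{-1}(\det)|\det|^{-r/2}$. Let $\hat\Phi$ be its Fourier transform on $\Mat_r(\Q_v)$ with respect to $\psi(\tr xy)$. Define
\[
h^\chi(y^{-1})=\hat\Phi(y)\,\chi^{-1}(\det y)\,|\det y|^{r/2}.
\]
The Godement--Jacquet functional equation \cite{GJ} says that, for irreducible unitary $\tau$ and sufficiently negative $\Re s$,
\begin{equation}\label{eq:GJ}
\tau_s(h^\chi)=\gamma(\tfrac12+s,\chi\times\tau)\,\tau_s(h).
\end{equation}

\subsubsection{The places in $S_0\cup\{\ell\}$}
Here $\pi_v$ is a subquotient of a principal series, unramified if $v$ is finite. Let $\chi_1,\dots,\chi_d$ be the inducing characters, each repeated $j$ times.

Fix $h_\infty\in C_c^\infty(G(\R))$. For finite $p\in S_0$, let $h_p$ be the idempotent of a fixed subgroup $K(p^e)$. These are specified in \S\ref{sec:proof} and do not depend on $\pi$. Let $h_\ell$ be the idempotent of $K((Q')^2)$. Put
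\[
\mu_v=h_v*\dots*h_v\quad(d\text{ factors}),\qquad \mu_v^*=h_v^{\chi_1}*\dots*h_v^{\chi_d}.
\]
On the support of $\mu_v^*$ we have $x^{-1}\in p^{-ed}\Mat_r(\Z_p)$ for finite $v=p\in S_0$, and $x^{-1}\in(Q')^{-2d}\Mat_r(\Z_\ell)$ for $v=\ell$.

\subsubsection{The primes dividing $Q$}
Here we put $\mu_p=e_\theta$.

\begin{lemma}\label{lem:wild}
Let $p^b\,\|\,Q$. There are $y_p\in\Z_p[\theta]^\times$ and a function $\mu_p^*$ of size $p^{O(a_p)}$, supported where $x^{-1}\in p^{-ja_p}y_pK(p^b)$, such that
\[
\tau_s(\mu_p^*)=\gamma(\tfrac12+s,\pi_p\times\tau)^j\,\tau_s(e_\theta)
\]
for all irreducible unitary $\tau$. If $\tau(e_\theta)\ne0$, then no constituent of $\tau$ is an unramified twist of a constituent of $\tilde\pi_p$.
\end{lemma}

\begin{proof}
For each constituent $V$ of $\pi_p$ we construct a function $e_\theta^V$ with $\tau_s(e_\theta^V)=\gamma(\frac12+s,V\times\tau)\tau_s(e_\theta)$, supported where $x^{-1}\in p^{-a(V)}y_VK(p^b)$ for some $y_V\in\Z_p[\theta]^\times$. Then $\mu_p^*$ is the convolution of these, each taken $j$ times. Here $a_p=\sum a(V)$, since no $V$ is unramified.

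Suppose first that $V=\chi$ is a character, of conductor exponent $e\ge2b$. Take $e_\theta^V=e_\theta^\chi$. Then $\hat\Phi(y)$ is a constant multiple of
\[
\int_{K(p^b)}\chi_\theta^{-1}(x)\,\chi^{-1}(\det x)\,\psi(\tr xy)\,dx .
\]
There is a unit $\alpha$ with $\chi(\det(1+u))=\psi(\alpha p^{-e}\tr u)$ for all $u\in p^{e-b}\Mat_r(\Z_p)$. Substitute $x\mapsto x(1+u)$ and average over such $u$. The integral vanishes unless, for some $x\in K(p^b)$,
\[
yx\equiv\alpha p^{-e}+M^{-2}\theta\pmod{p^{b-e}\Mat_r(\Z_p)} .
\]
So we may take $y_V=\alpha+p^eM^{-2}\theta$.

Now suppose that $\dim V\ge2$. The slope $a(V)/\dim V-1$ of $V$ is at least $4b-1$. By Deligne--Henniart \cite[Th\'eor\`eme 4.6]{DH}, there is $c_V\in\Q_p^\times$ of valuation $a(V)$ such that
\[
\epsilon(V\otimes U,\psi)=\det U(c_V)
\]
for every virtual representation $U$ of dimension zero whose slopes are less than half that of $V$. If $\tau(e_\theta)\neq0$, then $\tau$ has a $K(p^{2b})$-fixed vector. By preservation of depth \cite{ABPS}, the slopes of its parameter are then at most $2b-1$. The local $L$-factors are therefore trivial, and
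\[
\gamma(\tfrac12+s,V\times\tau)=\epsilon(\tfrac12,V)^r\,\omega_{\tau_s}(c_V),
\]
where $\omega$ denotes the central character. So we take for $e_\theta^V$ the translate of $\epsilon(\frac12,V)^re_\theta$ by the scalar matrix $c_V$.

For the last claim, note that $|\det x|$ is constant on the support of each $e_\theta^V$. So $\gamma(s,\pi_p\times\tau)$ is a monomial in $p^{-s}$ if $\tau(e_\theta)\ne0$. Let $\beta_1,\dots,\beta_l$ be the values at $p$ of the unramified characters in the tensor product of the two parameters. Up to a monomial, the $\gamma$-factor is $\prod_i(1-\beta_ip^{-s})/(1-\beta_ip^{1-s})$. Hence $\{\beta_i\}=\{p\beta_i\}$, which forces $l=0$.
\end{proof}

\subsubsection{The primes outside $S$}
For a partition $\lambda$ with at most $r$ parts, let $s_\lambda$ be the Schur polynomial. Let $T_\lambda$ be the spherical Hecke function with Satake transform $s_\lambda$. It is supported on integral matrices $x$ with $|\det x|=p^{-|\lambda|}$.

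Let $\mathbf a_p$ and $\tilde{\mathbf a}_p$ be the multisets of inverse roots of $L(s,\pi_p)^j$ and $L(s,\tilde\pi_p)^j$. Here $\pi_p$ may be ramified. Put
\begin{align*}
\mu_p(x)&=\sum_\lambda s_\lambda(\mathbf a_p)\,p^{-|\lambda|/2}\,T_\lambda(x),\\
\mu_p^*(x)&=\epsilon(\tfrac12,\pi_p)^{jr}\sum_\lambda s_\lambda(\tilde{\mathbf a}_p)\,p^{-|\lambda|/2}\,T_\lambda(p^{ja_p}x^{-1}).
\end{align*}
Let $\tau$ be unramified. By Cauchy's identity, in their respective half-planes of convergence these act on the spherical vector of $\tau_s$ by
\[
L(\tfrac12+s,\pi_p\times\tau)^j\qquad\text{and}\qquad\epsilon(\tfrac12+s,\pi_p\times\tau)^jL(\tfrac12-s,\tilde\pi_p\times\tilde\tau)^j .
\]
On the support of $\mu_p^*$ we have $x^{-1}\in p^{-ja_p}\Mat_r(\Z_p)$.

\subsection{The global identity}
Let $\mu=\otimes_v\mu_v$ and $\mu^*=\otimes_v\mu_v^*$. For a sufficiently large fixed $s_0$, the measures $|\det|^{s_0}\mu$ and $|\det|^{-s_0}\mu^*$ have total variation at most $C^{O(1)}$.

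\begin{proposition}\label{prop:sum}
For every $\cW\in C_c^\infty([G])$ we have $\cW*\mu=\cW*\mu^*$.
\end{proposition}

\begin{proof}
We test against $\varphi\in C_c^\infty([G])$. Write $[G]=\R_{>0}\times[G]^1$ and take Mellin transforms in the first variable. The components $\varphi_s,\cW_s\in L^2([G]^1)$ are entire in $s$, and they decay rapidly on vertical strips in every Sobolev norm. Decompose $L^2([G]^1)$ as a direct integral of irreducible unitary representations $\tau$. With $\langle\ ,\ \rangle$ the bilinear pairing, we get
\[
\int_{[G]}(\cW*\mu)\varphi=\int_{\Re s=s_0}\int_\tau\bigl\langle\tau_s(\mu)\varphi_{s,\tau},\cW_{-s,\tilde\tau}\bigr\rangle\,d\tau\,\frac{ds}{2\pi i}.
\]
The same formula holds for $\mu^*$, on the line $\Re s=-s_0$.

Only those $\tau$ contribute that have bounded level, are unramified outside $S$, and satisfy $\tau_p(e_\theta)\ne0$ for $p\mid Q$. By the spectral theorem of Langlands and by \cite{MW1}, each $\tau$ is an isobaric sum of representations $\tau_i|\det|^{z_i}$, with $\tau_i$ unitary cuspidal and $|\Re z_i|\le r/2$. Since $Q>1$, the last claim of Lemma \ref{lem:wild} shows that no $\tau_i$ is a twist of $\tilde\pi$ by a power of $|\det|$. Hence $L^S(s,\pi\times\tau)$ is entire. On vertical strips it is polynomially bounded in $s$ and in the archimedean parameters of $\tau$.

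Let $\mu^0=\otimes_{v\in S}\mu_v\otimes\bigotimes_{p\notin S}1_{K_p}$. By the local identities above and the global functional equation, the entire operator-valued function
\[
L^S(\tfrac12+s,\pi\times\tau)^j\,\tau_s(\mu^0)
\]
equals $\tau_s(\mu)$ for $\Re s=s_0$ and equals $\tau_s(\mu^*)$ for $\Re s=-s_0$. The claim follows by shifting the contour.
\end{proof}

We also need to truncate $\mu^*$ at infinity. For $\chi=\sgn^\epsilon|\cdot|^{s_i}$ with $|\Re s_i|\le A$, integration by parts shows that $\hat\Phi(y)$ decays rapidly in $\|y\|/(1+|s_i|)$. Let $\mu^\flat$ be obtained from $\mu^*$ by restricting each factor $h_\infty^{\chi}(y^{-1})$ to $\|y\|\le(1+|s_i|)C^{\eps/d}$. Since $C(\pi_\infty)\asymp\prod_{i\le n}(1+|s_i|)$, we have
\begin{equation}\label{eq:flat}
\|x_\infty^{-1}\|\ll C(\pi_\infty)^jC^\eps\ \text{ on the support of }\mu^\flat,\qquad
\int|\det|^{-s_0}\,d|\mu^*-\mu^\flat|\ll C^{-\infty}.
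\end{equation}

\section{Growth bounds for Eisenstein wave packets}\label{sec:eis}

\subsection{Construction}
For $\nu\in\C^k$, let $\mathcal I(\nu)$ be the representation of $G(\A)$ induced from $\sigma|\det|^{\nu_1}\otimes\dots\otimes\sigma|\det|^{\nu_k}$. Fix a nonzero factorizable $K$-finite flat section $\varphi_\nu$, spherical outside $S_0$. Let $E(\varphi_\nu)$ be its Eisenstein series, and put
\[
\cL(\nu)=\prod_{i<i'}L^{S_0}(1+\nu_i-\nu_{i'},\sigma\times\tilde\sigma).
\]
We use two standard facts.

\begin{enumerate}[(a)]
\item The Whittaker coefficient of $\cL(\nu)E(\varphi_\nu)$ is a product $\prod_vW_{\nu,v}$ \cite{Sh}. For $p\notin S_0$, the factor $W_{\nu,p}$ is spherical and $W_{\nu,p}(1)=1$. For $v\in S_0$, the factor $W_{\nu,v}(g)$ is a Jacquet integral. It is entire in $\nu$, and on vertical strips it grows at most exponentially in the differences $\nu_i-\nu_{i'}$, locally uniformly in $g$ \cite{Ja,vdB}.

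\item Let $\mathcal M(w,\nu)$ be the intertwining operator attached to a permutation $w$ of the $k$ blocks. By the Gindikin--Karpelevich formula and the rationality of normalized intertwining operators \cite{Ar}, the section $\cL(\nu)\mathcal M(w,\nu)\varphi_\nu$ is a product of the following factors:
\begin{itemize}
\item for each $i<i'$, the function $L^{S_0}(\nu_i-\nu_{i'},\sigma\times\tilde\sigma)$ if $w$ inverts the pair, and $L^{S_0}(1+\nu_i-\nu_{i'},\sigma\times\tilde\sigma)$ otherwise;
\item local $L$- and $\epsilon$-factors at $S_0$, and their inverses;
\item a section, spherical outside $S_0$, whose restriction to $K$ lies in a fixed finite-dimensional space and is rational in the $\nu_i-\nu_{i'}$ and the $p^{\nu_i-\nu_{i'}}$, $p\in S_0$.
\end{itemize}
\end{enumerate}

Choose a nonzero entire function $H_0$ of the differences $\nu_i-\nu_{i'}$ that clears the denominators of all factors in (b), for all $w$. We can take a product of polynomials, exponential polynomials and reciprocals of gamma functions. Thus $H_0$ grows at most exponentially on vertical strips. Let $H_1\neq0$ be the Mellin transform of an element of $C_c^\infty(\R_{>0})$. Put
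\[
H(\nu)=H_0(\nu)\,H_1\Bigl(\sum_i\nu_i\Bigr)\exp\Bigl(\sum_{i<i'}(\nu_i-\nu_{i'})^2\Bigr).
\]
Then $H(\nu)\cL(\nu)\mathcal M(w,\nu)\varphi_\nu$ is entire and decays rapidly on vertical strips. This remains true if we delete some of the global $L$-factors in (b), or multiply by Jacquet integrals.

For $x\in\R^k$, define
\[
\phi_x^\circ=\int_{\Re\nu=\nu^0}H(\nu)\,e^{\langle x,\nu\rangle}\,\cL(\nu)E(\varphi_\nu)\,d\nu,\qquad
\phi_x=\Bigl(\prod_{p\mid M}\cE_p\Bigr)\phi_x^\circ,
\]
where $\nu^0$ lies in the domain of absolute convergence. Write $\osc(x)=\max|x_i-x_{i'}|$. These functions have the following properties.
\begin{itemize}
\item $\phi_x^\circ$ is a pseudo-Eisenstein series attached to Schwartz data. So it is rapidly decreasing, and $\sup|\phi_x^\circ|\ll e^{O(\osc x)}$.
\item Adding a multiple of $(1,\dots,1)$ to $x$ translates $|\phi_x|$ by a central element. By the choice of $H_1$, the function $\phi_x$ is supported where $|\det g|\asymp e^{-\sum x_i}$.
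\item For $p\mid M$, the local component of $\mathcal I(\nu)$ has the form $I(t)$. So by Lemma \ref{lem:ind}, $\phi_x$ is right invariant under $J:=\prod_{p\mid M}\Z_p[\theta]^\times$.
\end{itemize}

\subsection{Main statement}
For $g\in G(\A)$, put
\[
\alpha(g)=\#\bigl\{v\in\Q^r:\ vg_\fin\in\hat\Z^r,\ \|vg_\infty\|\le\sqrt r\,|\det g|^{1/r}\bigr\}.
\]
This function on $[G]$ is invariant under $K$ and under the centre. It measures how far $g$ lies in the cusp. The next result plays the role of \cite[Theorem 4.1]{N2}.

\begin{proposition}\label{prop:growth}
We have $\int_{[G]}|\phi_x|^2\alpha\ll M^\eps e^{2k\osc(x)}$.
\end{proposition}

For $0\le i<r$, let $U_i$ be the unipotent radical of the standard parabolic subgroup of type $(i,1,\dots,1)$. Put
\[
W_i\phi(g)=\int_{U_i(\Q)\backslash U_i(\A)}\phi(ug)\,\psi(u_{i+1,i+2}+\dots+u_{r-1,r})^{-1}\,du .
\]

\begin{lemma}\label{lem:parseval}
\begin{enumerate}[(i)]
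\item Let $\phi$ be a smooth function on $P(\Q)\backslash G(\A)$, and let $\omega\ge0$ be a function of $\row g$ and $|\det g|$. Then
\[
\int_{P(\Q)\backslash G(\A)}|\phi|^2\omega=\sum_{i=0}^{r-1}\int_{\GL_i(\Q)U_i(\A)\backslash G(\A)}|W_i\phi|^2\omega .
\]
\item Let $f$ be smooth and compactly supported modulo $N(\A)$, with $f(ug)=\psi(u)^{-1}f(g)$. Put $F(g)=\sum_{\gamma\in N(\Q)\backslash P(\Q)}f(\gamma g)$. Then
\[
\int_{P(\Q)\backslash G(\A)}|F|^2=\int_{N(\A)\backslash G(\A)}|f|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Parseval's identity along the last column of $N$. The trivial character gives the term $i=r-1$. The other characters form one $\GL_{r-1}(\Q)$-orbit, with stabilizer $P_{r-1}(\Q)$. Unfold this orbit and repeat with the previous column. This proves (i).

In (ii), the sum over $P_{r-1}(\Q)\backslash\GL_{r-1}(\Q)$ is already the Fourier expansion along the last column, and it has no constant term. The same holds at each later step.
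\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
We may assume that $\sum x_i=0$, so that $|\det g|\asymp1$ on the support of $\phi=\phi_x$. Let $s=1+\eps$. Let $\Phi$ be the characteristic function of the product of $\hat\Z^r$ and a large fixed ball. By Minkowski's theorem, at least half of the vectors counted by $\alpha$ are nonzero. Unfolding the sum over these, we get
\[
\int_{[G]}|\phi|^2\alpha\ll\int_{P(\Q)\backslash G(\A)}|\phi(g)|^2\,\Phi(\row g)\,|\det g|^s\,dg=\sum_{r'=0}^{r-1}\mathcal J_{r'},
\]
where the $\mathcal J_{r'}$ are the terms in Lemma \ref{lem:parseval}(i).

Fix $r'$, and put $r''=r-r'$. The function $W_{r'}\phi$ is the $G''$-Whittaker coefficient of the constant term of $\phi$ along the parabolic subgroup of type $(r',r'')$. By \cite[II.1.7]{MW2}, this constant term vanishes unless $m\mid r'$. If $m\mid r'$, it is a sum, over shuffles $w$, of pseudo-Eisenstein series on $G'\times G''$. Their sections are $\cE\xi_w(\nu)$, where $\cE=\prod_{p\mid M}\cE_p$ and
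\[
\xi_w(w\nu)=H(\nu)\,e^{\langle x,\nu\rangle}\,\cL(\nu)\,\mathcal M(w,\nu)\varphi_\nu .
\]

Write $\nu=(\nu',\nu'')$. Taking the $G''$-Whittaker coefficient divides by the analogue $\cL''(\nu'')$ of $\cL$. A shuffle inverts no pair within $\nu''$, so $\cL''(\nu'')$ is one of the subproducts in (b). We may therefore move the $\nu''$-contour to $\Re\nu''=0$.

For fixed $\nu''$, $g''$ and $\kappa\in K$, we are left with a pseudo-Eisenstein series on $G'$. We compute its norm with weight $|\det g'|^s$ by the inner product formula \cite[II.2.1]{MW2}. All of the intertwined sections are entire and rapidly decaying, so we may move the contour in that formula to $\Re\nu'=(-s/2,\dots,-s/2)$. There the intertwining operators of $G'$ are unitary. The Iwasawa decomposition and Minkowski's inequality now give
\begin{equation}\label{eq:J}
\mathcal J_{r'}^{1/2}\ll\sum_w\int_{\Re\nu''=0}\Bigl(\int_{\Re\nu'=-s/2}\cN\bigl(\cE\xi_w(\nu)\bigr)\,|d\nu'|\Bigr)^{1/2}|d\nu''| ,
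\end{equation}
where $\cN$ is the adelic version of \eqref{eq:N}.

After the scalar factors are removed, $\cN$ is a product of local integrals, which we bound in turn.
\begin{itemize}
\item At the primes outside $S$ we have the unramified Rankin--Selberg integral for $G''\times G''$. The product of these is at most $L^S(s,\sigma\times\tilde\sigma)^{k^2}\ll1$.
\item At $p\mid M$, Lemma \ref{lem:N} applies, because unitary induction is irreducible for general linear groups. These places contribute $M^{O(\eps)}$.
\item At $v\in S_0$ we use \eqref{eq:iw}. For finite $v$, the factor $|\det h|$ is bounded on the support. For $v=\infty$ it is absorbed by finitely many derivatives of the Whittaker function, since a simple root vector acts on the diagonal torus as multiplication by the root, up to a constant. On the unitary axis, the Jacquet integral is a fixed multiple of an isometry from the induced model to the Kirillov model \cite[Appendix A]{FLO}. So these places contribute a polynomial in $|\nu|$ times the squared norm of the section.
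\end{itemize}
On the contour in \eqref{eq:J}, the exponential factor in $\xi_w$ is at most $e^{k\osc(x)}$. The rapid decay noted after the definition of $H$ makes the integrals converge, and the proposition follows.
\end{proof}

\section{A counting estimate}\label{sec:count}

Let $y_1,y_2\in\hat\Z[\theta]$ be invertible modulo $M$ and modulo $Q$ respectively, and let $\rho,\rho^*>0$. For $g\in[G]$, let $\mathsf n(g)$ be the number of rows $v\in\Q^r$ with
\[
vg_\fin\in\row y_1+M\hat\Z^r,\qquad\|vg_\infty\|\le\rho\,|\det g|^{1/r}.
\]
Put $\mathsf n^*(g)=1$ if there is a column $w\in\Q^r$ with
\[
g_\fin^{-1}w\in y_2\col+Q\hat\Z^r,\qquad\|g_\infty^{-1}w\|\le\rho^*|\det g|^{-1/r},
\]
and put $\mathsf n^*(g)=0$ otherwise. We give $J$ its probability Haar measure.

\begin{proposition}\label{prop:count}
Suppose that $Q^{0.7}\le\rho\le Q$ and $\rho^*\le Q^{0.99}$. Then, for all $g$,
\[
\int_J\mathsf n(gy)\,\mathsf n^*(gy)\,dy\ll M^\eps\,Q^{-1/(200r)}\,(\rho/M)^r\,\alpha(g).
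\]
\end{proposition}

Let $\mathcal A=(\Z/Q)[\theta]$. For $z\in\mathcal A$, let $\res(z)=\row z\col$ be the coefficient of $\theta^{r-1}$. The maps $z\mapsto\row z$ and $z\mapsto z\col$ identify $\mathcal A$ with rows and with columns modulo $Q$. The pairing $\res(zz')$ is perfect. Write $e_Q(u)=e^{2\pi iu/Q}$.

\begin{lemma}\label{lem:kl}
For $a_1\in\mathcal A$, $a_2\in\mathcal A^\times$ and $0\ne h\in\Z$, we have
\[
\sum_{z\in\mathcal A^\times}e_Q\bigl(\res(a_1z+ha_2z^{-1})\bigr)\ll|h|^{r/2}Q^{r/2+\eps}.
\]
\end{lemma}

\begin{proof}
The ideal $I=\theta^{r/2}\mathcal A$ has $Q^{r/2}$ elements. It has square zero and is its own orthogonal complement. Substitute $z\mapsto z(1+u)$ and average over $u\in I$. Only those $z$ with $a_1\equiv ha_2z^{-2}\pmod I$ remain.

The ratio $\zeta$ of two such $z$ satisfies $\zeta^2\equiv1$ modulo $I$ and $Q/(h,Q)$. Modulo $Q/(h,Q)$ there are $O(Q^\eps)$ choices for the constant term of $\zeta$. There are then at most two choices for each further coefficient of degree less than $r/2$. So $O(|h|^{r/2}Q^\eps)$ classes modulo $I$ remain.
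\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
We may assume that $g_\fin=\kappa\in G(\hat\Z)$, and that $|\det g_\infty|=1$. For $v\in\Z^r$, define $z(v)\in\hat\Z[\theta]$ by $v\kappa=\row z(v)$.

The vector $v$ satisfies the congruence in $\mathsf n(gy)$ exactly when $z(v)y\equiv y_1\pmod M$. This requires $z(v)$ to be a unit, and it then holds on a set of $y$ of measure $O(M^{-r+\eps})$. For such $y$, the congruence in $\mathsf n^*(gy)$ reads
\begin{equation}\label{eq:partner}
\kappa^{-1}w\equiv y_1y_2\,z(v)^{-1}\col\pmod Q .
\end{equation}
Let $X$ be the number of $v\in\Z^r$ with $\|vg_\infty\|\le\rho$ and $z(v)\in\mathcal A^\times$ for which \eqref{eq:partner} has a solution $w\in\Z^r$ with $\|g_\infty^{-1}w\|\le\rho^*$. Put $D=\lceil Q^{1/(200r)}\rceil$. It suffices to prove that
\begin{equation}\label{eq:X}
X\ll\rho^r\alpha(g)/D .
\end{equation}

Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of the lattice $\Z^rg_\infty$. The number of its points of length at most $R$ is $\asymp\prod_i(1+R/\lambda_i)$. In particular $\alpha(g)\asymp\prod_i(1+1/\lambda_i)$. If $\lambda_r>D$, then $1+\rho/\lambda_r\ll\rho/D$, and \eqref{eq:X} follows at once.

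Suppose that $\lambda_r\le D$. Then the lattice has a basis of vectors of length $O(D)$. The element $z(v)$ is a unit in $\mathcal A$ exactly when the last entry of $v\kappa$ is prime to $Q$. That entry is a linear form in $v$ which is nonzero modulo each prime. By the sieve of Eratosthenes, there is $v_0\in\Z^r$ with $z(v_0)\in\mathcal A^\times$ and $\|v_0g_\infty\|\ll DQ^\eps$. Put $a_2=y_1y_2z(v_0)$.

If $v$ is counted by $X$, with solution $w$, then
\[
\res\bigl(a_2z(v)^{-1}\bigr)\equiv v_0w\pmod Q,\qquad|v_0w|\le\|v_0g_\infty\|\rho^*\le Q/(10D).
\]
We detect this with the Fej\'er kernel and obtain
\[
X\ll\frac1D\sum_{|h|\le D}\Bigl|\sum_{\substack{v\in\Z^r\\ z(v)\in\mathcal A^\times}}e^{-\pi\|vg_\infty\|^2/\rho^2}\,e_Q\bigl(h\res(a_2z(v)^{-1})\bigr)\Bigr| .
\]
The term $h=0$ contributes $O(\rho^r\alpha(g)/D)$. For $h\ne0$ we apply Poisson summation modulo $Q$ and Lemma \ref{lem:kl}. The inner sum is then at most $O(D^{r/2}Q^{r/2+\eps})$ times
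\[
\Bigl(\frac\rho Q\Bigr)^r\sum_{w\in\Z^r}e^{-\pi\rho^2\|g_\infty^{-1}w\|^2/Q^2}=\sum_{v\in\Z^r}e^{-\pi Q^2\|vg_\infty\|^2/\rho^2}\ll\alpha(g).
\]
Since $\rho\ge Q^{0.7}$, we have $D^{r/2}Q^{r/2+\eps}\ll\rho^r/D$. This proves \eqref{eq:X}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The Poincar\'e series}
We define a function $f^\circ=\otimes_vf_v$ on $G(\A)$, compactly supported modulo $N(\A)$ and transforming under $N(\A)$ by $\psi^{-1}$.
\begin{itemize}
\item For $p\mid M$, let $f_p$ be given by \eqref{eq:fp}.
\item For $p\notin S$, let $f_{p,\lambda}$ be the right $K_p$-invariant function supported on $Np^\lambda K_p$ with value $\delta_B^{1/2}(p^\lambda)$ at $p^\lambda$. Put $f_p=f_{p,0}$. The $f_{p,\lambda}$ are orthonormal. The Casselman--Shalika formula is equivalent to the identity $f_p*T_\lambda=f_{p,\lambda}$.
\item For $v\in S_0$, fix smooth $f_v$, and the functions $h_v$ of \S\ref{sec:sum}, so that the entire function
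\[
Z(\nu)=\prod_{v\in S_0}\int_{N\backslash G}(f_v*\mu_v)\,W_{\nu,v}
\]
is nonzero at $\nu=0$. This is possible because $W_{0,v}\ne0$, as $\mathcal I(0)$ is irreducible and generic, and we may take $h_v$ to be an approximate identity.
\end{itemize}
The functions $H$ and $Z$ do not depend on $\pi$. Put
\[
f=f^\circ*\mu,\qquad\cW(g)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}f^\circ(\gamma g),\qquad\Psi=\cW*\mu .
\]
Then $\Psi(g)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}F(\gamma g)$, where $F$ is attached to $f$ as in Lemma \ref{lem:parseval}(ii). On each compact range of $|\det g|$, the function $f$ is compactly supported modulo $N(\A)$.

For $1\le Y\le C^{O(1)}$, Lemma \ref{lem:parseval}(ii) and Rankin's trick give
\begin{equation}\label{eq:F}
\int_{\substack{P(\Q)\backslash G(\A)\\|\det g|\asymp1/Y}}|F|^2\ll Y^\eps\prod_{p\notin S}\sum_\lambda\frac{|s_\lambda(\mathbf a_p)|^2}{p^{(1+\eps)|\lambda|}}\ll C^{O(\eps)}.
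\end{equation}
Indeed, by Cauchy's identity the factor at $p$ is $L(1+\eps,\pi_p\times\tilde\pi_p)^{j^2}$ if $\pi_p$ is unramified, and it is $O(1)$ otherwise. So \eqref{eq:Li} applies.

\subsection{The period}
Put
\[
\Lambda(z)=\bigl(C^{m(z/2-1/4)}L^S(\tfrac12+z,\pi\times\sigma)\bigr)^j,\qquad\cG(\nu)=H(\nu)Z(\nu)\prod_{i=1}^k\Lambda(\nu_i).
\]
These functions are entire, since $\pi$ is ramified and $\sigma$ is unramified at the primes dividing $Q$. At those primes the local $L$-factor of $\pi\times\sigma$ is trivial. Since $\ell\ll\log C$, the bound \eqref{eq:convex} gives $\Lambda(z)\ll C^\eps(1+|z|)^{O(1)}$ for $|\Re z|\le\frac12$.

For $u\in\R^k$, put $|u|=\sum|u_i|$ and
\[
\hat\cG(u)=\int_{\Re\nu=0}\cG(\nu)\,e^{\langle u,\nu\rangle}\,d\nu .
\]
Moving each contour to $\Re\nu_i=-\frac12\sgn u_i$ gives
\begin{equation}\label{eq:trivial}
\hat\cG(u)\ll C^\eps e^{-|u|/2}.
\end{equation}

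Now let $x_i=u_i+\frac12jm\log C$. Then $\phi_x$ is supported where $|\det g|\asymp1/Y$, with
\[
Y=C^{jr/2}e^{\sum u_i}.
\]
Unfolding $\Psi$ turns $\int\Psi\phi_x$ into the integral of $f$ against the Whittaker coefficient of $\phi_x$. Take all $\Re\nu_i$ large. The local integrals are then $\prod_iL(\frac12+\nu_i,\pi_p\times\sigma_p)^j$ for $p\notin S$, and $c_p$ for $p\mid M$ by Lemma \ref{lem:W}(i). The places in $S_0$ give $Z(\nu)$. Shifting to $\Re\nu=0$, we find
\begin{equation}\label{eq:period}
\int_{[G]}\Psi\phi_x=c_M\,C^{jr/4}\,\hat\cG(u),\qquad c_M=\prod_{p\mid M}c_p=M^{-r^2/2+o(1)} .
\end{equation}

\begin{proposition}\label{prop:key}
If $|u|\le\frac1{1000}\log Q$, then $\hat\cG(u)\ll C^\eps\,Q^{-1/(400r)}e^{2k|u|}$.
\end{proposition}

\begin{proof}
Throughout we assume that $|\det g|\asymp1/Y$. Let $c_0$ be a sufficiently large fixed power of the product of the primes in $S_0$.

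\emph{Rows.} Suppose that $F(\gamma g)\ne0$ with $\gamma\in G(\Q)$. Then $\row\gamma g$ is bounded at the places of $S_0$ and integral outside $S$. At $p^b\,\|\,M$ it lies in $M^{r-1}(\row+p^b\Z_p^r)$. Hence $v=c_0M^{1-r}\row\gamma$ is counted by $\mathsf n(g)$, with $y_1=c_0$ and
\[
\rho\asymp Y^{1/r}M^{1-r}.
\]

\emph{Columns.} Suppose that $(\cW*\mu^\flat)(g)\ne0$. Then $\gamma g=g_0x_0$ for some $\gamma\in G(\Q)$, with $g_0$ in the support of $f^\circ$ and $x_0$ in the support of $\mu^\flat$. The column $g_0^{-1}\col$ is bounded at the places of $S_0$ and integral outside $S$. At $p^b\,\|\,M$ it lies in $M^{r-1}(\col+p^b\Z_p^r)$. We have $g^{-1}\gamma^{-1}\col=x_0^{-1}g_0^{-1}\col$. Put
\[
w=c_0\,C(\pi_\fin)^j\,(Q')^{2d}\,M^{1-r}\,\gamma^{-1}\col .
\]
By the support conditions in \S\ref{sec:sum}, the column $g_\fin^{-1}w$ is integral. It is congruent modulo $Q$ to $y_2\col$, for a unit $y_2$ that does not depend on $g$. Together with \eqref{eq:flat}, this shows that $\mathsf n^*(g)=1$, with
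\[
\rho^*\asymp C^{j+\eps}(Q')^{2d}M^{1-r}Y^{-1/r}.
\]

\emph{Sizes.} We have $C^{j/2}=Q^{j\beta}$ and $M^{r-1}=Q^{r-3/4+o(1)}$. By \eqref{eq:r} and \eqref{eq:d},
\[
Q^{0.73}\le\rho\le Q^{0.77},\qquad\rho^*\le Q^{0.761+0.9/4}\le Q^{0.99}.
\]
So Proposition \ref{prop:count} applies.

\emph{The estimate.} By Proposition \ref{prop:sum}, we have $\Psi=\cW*(\mu^*-\mu^\flat)$ wherever $\mathsf n^*=0$. Both $\|\cW\|_1$ and $\sup|\phi_x|$ are at most $C^{O(1)}$. So by \eqref{eq:flat}, this region contributes $O(C^{-\infty})$ to the period.

On the remaining region we unfold $\Psi$ to the mirabolic quotient. The Cauchy--Schwarz inequality and \eqref{eq:F} give
\[
\int_{[G]}|\Psi\phi_x|\,\mathsf n^*\le\int_{P(\Q)\backslash G(\A)}|F\phi_x|\,\mathsf n^*\ll C^\eps\Bigl(\int_{[G]}|\phi_x|^2\,\mathsf n\,\mathsf n^*\Bigr)^{1/2}.
\]
Since $\phi_x$ is $J$-invariant, we may replace $\mathsf n\,\mathsf n^*$ by its average over $J$. By Propositions \ref{prop:count} and \ref{prop:growth},
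\[
\int_{[G]}|\phi_x|^2\,\mathsf n\,\mathsf n^*\ll C^\eps\,Q^{-1/(200r)}\,YM^{-r^2}e^{2k|u|}.
\]
Finally, $Y^{1/2}\le C^{jr/4}e^{|u|/2}$. Comparing with \eqref{eq:period} gives the claim.
\end{proof}

\subsection{Conclusion}
By Fourier inversion and \eqref{eq:trivial},
\[
\cG(\nu)\ll\int_{\R^k}|\hat\cG(u)|\,e^{|u|/4}\,du\qquad(|\Re\nu_i|\le\tfrac14).
\]
We use Proposition \ref{prop:key} for $|u|\le(\log Q)/(2000r^2)$, and \eqref{eq:trivial} for the remaining $u$. This gives
\begin{equation}\label{eq:G}
\cG(\nu)\ll C^\eps Q^{-1/(16000r^2)}\qquad(|\Re\nu_i|\le\tfrac14).
\end{equation}

To pass to the central value, we average $\log|\cG|$ over the torus $|\nu_1|=\dots=|\nu_k|=\frac14$. There are three kinds of factor.
\begin{itemize}
\item The function $HZ$ is entire, nonzero and independent of $\pi$. So $\log|HZ|$ has mean $O(1)$.
\item By subharmonicity, the mean of $\log|C^{m(z/2-1/4)}L(\frac12+z,\pi\times\sigma)|$ over $|z|=\frac14$ is at least its value at $z=0$.
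\item The quotient $L^S/L$ is a product of $O(1)$ factors $1-\zeta p^{-z}$, with $\zeta\in\C$ and $p\in S_0\cup\{\ell\}$. Such a factor has $O(\log p)$ zeros in $|z|\le2$. Its absolute value is $\gg\min(1,\Delta)$, where $\Delta$ is the distance from $z$ to the nearest zero. So the mean of its logarithm is at least $-O(\log p)$.
\end{itemize}
Since $\ell\ll\log C$, we deduce from \eqref{eq:G} that
\[
\bigl(C^{-m/4}\,|L(\tfrac12,\pi\times\sigma)|\bigr)^{jk}\ll C^\eps Q^{-1/(16000r^2)} .
\]
We have $Q\ge C^\eta$, and $j,k,r$ are bounded in terms of $m$ and $\eta$. This proves Theorem \ref{thm:main}. \qed

\end{document}
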